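\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ind}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\go}{\omega}
\newcommand{\gL}{\Lambda}
\newcommand{\tf}{\textsc{f}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\up}{\mu^{\rm up}}
\newcommand{\lo}{\mu^{\rm lo}}

\begin{document}

\title[Symmetry breaking and correlation length for random pinning]{Symmetry breaking and correlation length for the free field with random pinning}
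\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Gaussian free field on $\Z^d$, $d\ge3$, interacting with a flat substrate which carries bounded IID charges. We prove that in the localized phase, close to the critical point, disorder breaks the up-down symmetry. Zero boundary conditions produce an even mixture of two distinct extremal Gibbs states, and any positive constant boundary condition selects one of them. This behavior was conjectured by Giacomin and Lacoin. In each state correlations decay exponentially, and on the critical scale the disorder-averaged two-point function is asymptotic to a massive Green function with an explicit mass. In particular the second-moment correlation length $\xi$ and the free energy $\tf$ satisfy $\xi^{-2}\sim2\sigma^{-2}\tf|\log\tf|$, where $\sigma^2$ is the variance of the free field, whatever the law and the (nonzero) strength of the disorder.
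\end{abstract}

\maketitle

\section{Introduction and motivations}

This paper addresses two questions about disordered pinning models.

\begin{itemize}
\item {\sl The relation between correlation length and free energy.} An interface $\phi:\Z^d\to\R$ receives a random reward or penalty at each site where it is close to height zero. When the mean reward exceeds a critical value the free energy $\tf$ becomes positive. One would like to know how the correlation length diverges as $\tf\to0$.

For $d=1$ the interface is a directed polymer, and correlations decay exponentially in the whole localized phase \cite{GT,GZ}. Toninelli \cite{T} proved, by coupling two independent copies of the polymer, that the quenched correlation length is at most of order $\tf^{-1-\epsilon}$. For the simple random walk it equals $1/\tf$ \cite{T2}. These proofs use the renewal structure of the contact set, which is absent for $d>1$.

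In higher dimension the basic model is the lattice Gaussian free field. For homogeneous $\delta$-pinning, the order of the correlation length was found by Bolthausen and Velenik \cite{BV}; see also \cite{V}. The disordered model was studied in \cite{CM,GL1,L,GL2}. For $d\ge3$, Giacomin and Lacoin located the critical point \cite{GL1} and obtained the exact asymptotics of $\tf$ \cite{GL2}. The free energy vanishes quadratically instead of linearly, so disorder is relevant. To our knowledge, nothing has been proved about Gibbs states or decay of correlations near the disordered critical point.

\item {\sl Symmetry breaking induced by disorder.} It is also shown in \cite{GL2} that, at a small distance $h$ from the critical point, $|\phi_x|$ is about $\sigma\sqrt{2|\log h|}$ at most sites. The sign of $\phi$ was left open. In \cite[Section 1.5.2]{GL2} it is conjectured that for small $h$ most of the interface lies on one side of the substrate, that the side is chosen by a fair coin under zero boundary conditions, and that every positive constant boundary condition selects the upper side. The homogeneous localized model has no such ordered phase (Remark \ref{rem:large}).
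\end{itemize}

The two questions have to be treated together, because truncated correlations of the height can decay only once a phase has been selected. We answer both for $d\ge3$, bounded charges and small $h$. We construct the two phases and prove the conjectured behavior of the sign. We then show that each phase is exponentially mixing, and that its second-moment correlation length is asymptotic to an explicit constant times $h^{-1}|\log h|^{-1/2}$.

\section{Notations and main results}

Let $d\ge3$. We write $|x|$ for the sup norm, which is used for all distances and diameters, and $\|x\|$ for the Euclidean norm. Set
\[
B_n(x)=\{y:|y-x|<n\},\qquad S_n(x)=\{y:|y-x|=n\},
\]
omitting $x$ when $x=0$. Let $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$, $G=(-\Delta)^{-1}$, $\sigma^2=G(0,0)$ and $\cG_m(x)=(m^2-\Delta)^{-1}(0,x)$. For finite $\gL$, let $G_\gL$ be the Dirichlet Green function and $\Pi_\gL\eta$ the harmonic extension to $\gL$ of a function $\eta$ given outside $\gL$. We abbreviate $\Pi_n\eta(x)=\Pi_{B_n(x)}\eta(x)$.

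The free field $\bP^\eta_\gL$ equals $\eta$ outside $\gL$. In $\gL$ it has density proportional to $\exp(-\frac12\sum(\phi_x-\phi_y)^2)$, the sum running over the edges which meet $\gL$. The charges $\{\go_x\}$ are IID, bounded and not constant, with law $\bbP$. We fix $\beta>0$ and put
\[
1+w_x=\frac{e^{\beta\go_x+h}}{\bbE e^{\beta\go_0}},\qquad
\delta_x=\ind_{\{|\phi_x|\le1\}},\qquad W_A=\prod_{x\in A}(1+w_x\delta_x).
\]
The pinning model is
\begin{equation}
\frac{d\mu^\eta_\gL}{d\bP^\eta_\gL}=\frac{W_\gL}{Z^\eta_\gL},\qquad Z^\eta_\gL=\bE^\eta_\gL W_\gL .
\end{equation}
A measure is {\sl Gibbs in} $\gL$ if its conditional law given the field outside $\gL$ is $\mu^\phi_\gL$. It is a Gibbs state if this holds for every finite $\gL$.

The free energy is $\tf(h)=\lim_N|B_N|^{-1}\bbE\log Z^0_{B_N}$. By \cite{GL1,GL2} the critical point is $h=0$ and, as $h\downarrow0$,
\begin{equation}\label{eq:F}
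\tf(h)\sim f_*:=\frac{h^2}{2v},\qquad v:=\operatorname{Var}\Big(\frac{e^{\beta\go_0}}{\bbE e^{\beta\go_0}}\Big).
\end{equation}
Let $\gamma$ be the centered Gaussian density of variance $\sigma^2$, and let $\rho(z)=\int_{-1}^1\gamma(y-z)\,dy$ be the contact probability of a free field of mean $z$. For small $h>0$ define the height $a>0$ and the mass $m$ by
\begin{equation}\label{eq:am}
\rho(a)=\rho_*:=\frac hv,\qquad m=h\sqrt{\frac{2|\log h|}{v\sigma^2}} .
\end{equation}
Then $a\sim\sigma\sqrt{2|\log h|}$ and $m^2\sim v\rho'(a)^2$.

Our first result describes the infinite-volume limit. Let $\mathcal M_N$ be the fraction of sites of $B_N$ at which $\phi>0$.

\begin{theorem}\label{th:phases}
There is $h_0>0$ such that for $0<h\le h_0$ there exists a translation covariant family of Gibbs states $\mu^+=\mu^+_\go$, almost surely extremal, with the following properties. The number $\varrho(h):=\bbE\mu^+(\phi_0>0)$ lies in $(1/2,1)$, and as $h\downarrow0$
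\[
\varrho(h)\to1,\qquad \bbE\mu^+(\phi_0)=a+o(1).
\]
Let $\mu^-$ be the image of $\mu^+$ under $\phi\mapsto-\phi$.
\begin{enumerate}
\item For almost every $\go$, $\mu^0_{B_N}$ converges locally to $\frac12(\mu^++\mu^-)$. Under $\mu^0_{B_N}$, $\mathcal M_N$ converges in law to the uniform distribution on the two points $\varrho(h)$ and $1-\varrho(h)$.
\item For every constant $\alpha>0$ and almost every $\go$, $\mu^\alpha_{B_N}$ converges locally to $\mu^+$. Under $\mu^\alpha_{B_N}$, $\mathcal M_N\to\varrho(h)$ in probability.
\end{enumerate}
\end{theorem}

The second result concerns the averaged two-point function
\[
\mathcal C_h(x)=\bbE\Cov_{\mu^+}(\phi_0,\phi_x),
\]
which is nonnegative by the FKG inequality.

\begin{theorem}\label{th:mass}
Let $\epsilon\in(0,1)$ and $K<\infty$. If $h$ is small enough then, for every $x\in\Z^d$,
\begin{equation}\label{eq:main}
(1-\epsilon)\cG_{(1+\epsilon)m}(x)-\mathcal R(x)\le\mathcal C_h(x)\le(1+\epsilon)\cG_{(1-\epsilon)m}(x)+\mathcal R(x),
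\end{equation}
where $\mathcal R(x)=h^K\exp(-h|x|/|\log h|^7)$.
\end{theorem}

Since $\sum_x\cG_m(x)=m^{-2}$ and $\sum_x\|x\|^2\cG_m(x)=2d\,m^{-4}$, the susceptibility $\sum_x\mathcal C_h(x)$ is asymptotic to $m^{-2}$. Using also \eqref{eq:F}, the second-moment correlation length satisfies
\begin{equation}\label{eq:xi}
\xi:=\left(\frac{\sum_x\|x\|^2\mathcal C_h(x)}{2d\sum_x\mathcal C_h(x)}\right)^{1/2}
\sim\frac{\sigma\sqrt v}{h\sqrt{2|\log h|}}\sim\frac{\sigma}{\sqrt{2\tf|\log\tf|}} .
\end{equation}
The last expression involves neither $\beta$ nor the law of the charges.

General observables decorrelate exponentially as well.

\begin{theorem}\label{th:local}
Let $0<h\le h_0$. Let $f$ be a bounded function of the field on a finite set $A$, and $g$ a bounded function of the field at distance at least $k$ from $A$. Then
\[
\bbE|\Cov_{\mu^+}(f,g)|\le2|A|\,\|f\|_\infty\|g\|_\infty\exp(-hk/|\log h|^7).
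\]
\end{theorem}

\begin{rem}\label{rem:large}\rm
Suppose $w_0\ge0$ almost surely. This is the case for large $h$, and for all $h>0$ if $\beta=0$. Then $W_\gL$ is a decreasing function of $|\phi|$, and Lemma \ref{lem:mono} below gives
\[
0\le\mu^0_\gL(\operatorname{sgn}(\phi_x\phi_y))\le\bE^0_\gL\operatorname{sgn}(\phi_x\phi_y)\le C\,G(x,y).
\]
Hence $\mathcal M_N\to1/2$. The order found in Theorem \ref{th:phases} is therefore created by disorder, and it is lost at a second transition inside the localized region.
\end{rem}

\begin{rem}\rm
The conjectures of \cite{GL2} are formulated for all $h>0$, and we do not treat intermediate values of $h$. Also, the lower bound in \eqref{eq:main} is informative up to any fixed multiple of the distance $|\log h|/m$, but not beyond. This suffices for \eqref{eq:xi}. For the rate of decay as $|x|\to\infty$ at fixed $h$, we prove only that it is at least $h/|\log h|^7$.
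\end{rem}

\section{Sketch of the idea: monotonicity, cavity equation and coupling}

Inserting the weight at $x$ multiplies the partition function by $1+w_xq$, where $q$ is the contact probability at $x$ before the insertion. Since $q$ is independent of $w_x$, the mean gain in free energy is about $hq-vq^2/2$. A field whose local average is $\psi$ should therefore feel the potential $-h\rho(\psi)+v\rho(\psi)^2/2$. This potential has minima at $\pm a$, with curvature $v\rho'(a)^2$. This is the localization mechanism of \cite{GL2}. It already suggests the value of $m$, and our contribution is the proof.

The starting point is that $|\phi|$, together with the random-cluster bonds of its signs, is a monotone system. In this order, at $h=0$, each charge raises the averaged measure (Section \ref{sec:bonds}). For lower bounds we may thus delete whichever charges we like. Keeping only a shell of charges far from the boundary, we show that the field has locally a single sign, with very few low points (Section \ref{sec:low}). Upper bounds on the height come from free energy estimates (Section \ref{sec:high}).

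These rough bounds allow us to average over $w_x$ in the equation for $\Delta\mu(\phi_x)$. The maximum principle then shows that local averages of $|\phi|$ are very close to $a$. Once this is known, the response to a perturbation solves a linear equation with mass $m(1+o(1))$ (Section \ref{sec:cavity}).

All of this takes place in a box of side $h^{-1+o(1)}$. To reach larger distances we couple two independent copies, as in \cite{T}. The meeting time of two paths is replaced by a surface across which two interfaces can be exchanged (Section \ref{sec:coupling}). A renormalization argument shows that such surfaces exist with high probability (Section \ref{sec:long}).

\section{The auxiliary bond process}\label{sec:bonds}

From now on $h$ is small. The positive constants $c,C$ depend only on $d$, $\beta$ and the law of $\go_0$, and may change from line to line. A quantity is {\sl negligible} if it is $O(h^K)$ for every $K$, uniformly in the sites involved. An event $A$ is negligible for $\mu$ if $\bbE\mu(A)$ is. We use the scales
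\[
\ell=\lfloor e^a\rfloor,\qquad L=\lfloor a^{13}/h\rfloor .
\]
Note that $\ell=h^{-o(1)}$, that $\ell$ exceeds every power of $a$, and that $e^{-cmL}$ is negligible. We have $\bbE w_x=h+O(h^2)$, $\bbE w_x^2=v+O(h)$, and $M^{-1}\le1+w_x\le M$ for a constant $M$. The {\sl cavity measure} $\mu_x$ is $\mu$ with $w_x$ replaced by $0$. Its density with respect to $\mu$ lies in $[M^{-2},M^2]$.

The interaction is ferromagnetic, so $\mu^\eta_\gL$ satisfies the FKG inequality and increases with $\eta$. This gives a first bound on the height.

\begin{lemma}\label{lem:wall}
If $\eta'\ge|\eta|$ and $\eta'\ge C\sqrt{\log(2|\gL|)}$, then for every $\go$ and $z\ge0$
\[
\mu^\eta_\gL\big(|\phi_x|\ge\Pi_\gL\eta'(x)+z\big)\le4e^{-z^2/2\sigma^2}.
\]
\end{lemma}

\begin{proof}
Both $\mu^{\eta}_\gL$ and $\mu^{-\eta}_\gL$ are dominated by $\mu^{\eta'}_\gL(\,\cdot\mid\phi>1)=\bP^{\eta'}_\gL(\,\cdot\mid\phi>1)$, and $\bP^{\eta'}_\gL(\phi>1)\ge1/2$.
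\end{proof}

We will use the resulting moment bounds, together with the Cauchy--Schwarz inequality, to discard rare events without further comment.

Let now $\eta\ge0$ and $r=|\phi|$. Given $\phi$, declare each edge $e=xy$ meeting $\gL$ {\sl open} ($\bb_e=1$) independently with probability $1-e^{-2(\phi_x\phi_y)_+}$. Given $r$, the signs form an Ising model with couplings $r_xr_y$, and $\bb$ is its random-cluster representation. Thus, given $(r,\bb)$, the open clusters of $\gL$ which have an open edge to $\gL^c$ are positive, and the others carry independent fair signs. A factor $e^{J\phi_y}$ with $J\ge0$ may be included in the measure, by joining $y$ to an extra boundary site with value $J$.

For $D\subset\gL$, let $\cF_D$ be generated by $r$ outside $D$ and by the edges with no endpoint in $D$. These data determine a partition of the outer boundary $\partial D$ into connected classes, all of $\gL^c$ counting as one point. The next lemma is a form of the absolute-value FKG inequality; see \cite{LO,GKPPS}.

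\begin{lemma}\label{lem:mono}
Given $\cF_D$, the law of the remaining variables of $(r,\bb)$ depends only on $\go|_D$, on $r|_{\partial D}$ and on the partition. It is positively associated. It increases when $r|_{\partial D}$ increases or the partition is coarsened. In particular, if $r\le H$ on $\partial D$ and $J=0$, it lies between the laws of $(r,\bb)$ under $\mu^0_D$ and $\mu^H_D$.
\end{lemma}

\begin{proof}
The conditional density of $r|_D$ is a product of one-site factors and of the partition function of an Ising model with couplings $r_xr_y$, in which the spins of each class agree. By the Griffiths inequalities, the logarithm of this partition function has nonnegative first and second derivatives in the couplings. Merging two classes amounts to sending a coupling to infinity. The logarithm is therefore supermodular in $r|_D$ and the boundary data jointly, which is the FKG--Holley condition. Given $r$, the bonds follow a random-cluster measure. That measure is positively associated, and increases with the couplings and with the wiring.
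\end{proof}

\begin{lemma}\label{lem:delete}
If $\bbE w_x=0$ and $A$ is a decreasing event for $(r,\bb)$, then $\bbE\mu(A)\le\bbE\mu_x(A)$.
\end{lemma}

\begin{proof}
With $q=\mu_x(\delta_x)$,
\[
\mu(A)=\mu_x(A)+\frac{w_x}{1+w_xq}\Cov_{\mu_x}(\ind_A,\delta_x).
\]
The covariance is nonnegative by Lemma \ref{lem:mono}, and does not depend on $w_x$. The fraction is at most $w_x$, so its mean over $w_x$ is nonpositive.
\end{proof}

\section{The coupling inequality}\label{sec:coupling}

We use the cluster swapping of Sheffield \cite{S}. Let $\phi^1,\phi^2$ be independent fields, both Gibbs in a finite set $U$ for the same $\go$, and let $Y=\phi^1-\phi^2$. Declare each edge $xy$ to be a {\sl link} independently with probability $1-e^{-(Y_xY_y)_+}$. We write $\leftrightarrow$ for connection by links.

Given $\phi^1+\phi^2$, $|Y|$ and the fields outside $U$, the signs of $Y$ form an Ising model with couplings $|Y_xY_y|/2$. Indeed the pinning weights do not change when $\phi^1_x$ and $\phi^2_x$ are exchanged. The links are the random-cluster bonds of this model. Hence exchanging the two fields on clusters of links contained in $U$ preserves the joint law. We obtain three consequences, where $A\subset U$.

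First, the laws of $\phi^1|_A$ and $\phi^2|_A$ are at total variation distance at most
\begin{equation}\label{eq:tv}
P(A\leftrightarrow U^c).
\end{equation}
Second, if the two fields have the same law, $f$ depends on $\phi|_A$ and $g$ on $\phi|_{U^c}$, then
\begin{equation}\label{eq:cov}
2\Cov(f,g)=E\big[(f(\phi^1)-f(\phi^2))(g(\phi^1)-g(\phi^2));\,A\leftrightarrow U^c\big].
\end{equation}
Third, if both fields have law $\mu^\eta_U$, then
\begin{equation}\label{eq:cov2}
2\Cov(\phi_x,\phi_y)=E\big[|Y_xY_y|;\,x\leftrightarrow y\big].
\end{equation}

\section{Estimates on the distribution of low points}\label{sec:low}

Let $t=c_0a$, where the small constant $c_0$ is fixed in the next proof, and let $R_*=\lfloor h^{-1/(2d)}\rfloor$. A site is a {\sl defect} if one of its edges is closed, or if $r<t$ at the site or at one of its neighbors. A {\sl hole} is a cube $B_{5\ell}(x_0)$ in which all the $w_y$ have been replaced by $0$.

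\begin{proposition}\label{prop:low}
Let $\eta\ge0$, and let the environment have at most one hole. Suppose that $B_{16R_*}(x)\subset\gL$, or else that $\gL$ is a cube containing $B_{10\ell}(x)$ and $\eta\equiv a^2$. Then, for $1\le n\le\ell$,
\[
\bbE\mu^\eta_\gL\big(B_{10\ell}(x)\text{ contains at least $n$ defects}\big)\le h^{c\,n^{1/(d+1)}} .
\]
\end{proposition}

\begin{proof}
Take $x=0$. The event is decreasing. By Lemma \ref{lem:mono} we may shrink $\gL$, with zero values on the new part of the boundary. Once $|\gL|\le CR_*^d$, we may replace $h$ by $0$ in the weights at the cost of a factor $2$. After that we may delete any weights we wish, by Lemma \ref{lem:delete}.

{\sl Step 1: a Gaussian estimate.} Suppose that in $B_{11\ell}$ the field is Gaussian with covariance at most $G$, and that for some sign $s$ the mean of $s\phi$ is at least $2t$ there. If there are $n$ defects, then either there are at least $n/C$ sites with $s\phi<t$, or there are at least $n/C$ closed edges with $s\phi\ge t$ at both ends. The first event is bounded by Lemma \ref{lem:clump}. The second has probability at most $(C\ell^de^{-2t^2})^{n/C}$. So the desired bound holds.

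This settles the case where $\eta\equiv a^2$ and $0$ is within distance $16R_*$ of the boundary. Indeed, shrink $\gL$ to $\gL\cap B_{100R_*}$ and delete all the weights. The mean is then at least $ca^2$ on $B_{11\ell}$.

{\sl Step 2: a shell of charges.} In the remaining case choose $R\in\{R_*,4R_*\}$ such that $\Sigma=\{R\le|y|\le2R\}$ avoids the hole. Shrink $\gL$ to $B_{4R}$ and keep only the weights in $\Sigma$. Call $\nu$ the resulting measure, $Z$ its partition function and $\bP=\bP^0_{B_{4R}}$. Given the field outside $B_R$, the field inside is Gaussian. By Step 1 it suffices to show that, outside an event of $\bbE\nu$-probability $e^{-R}$, there is a sign $s$ such that
\begin{equation}\label{eq:shell}
s\,\Pi_{B_R}\phi\ge2t\quad\text{on }B_{R/2}.
\end{equation}

Shifting the field by $C\sqrt{\log R}$ on $B_{3R}$ and using the relative entropy inequality gives $Z\ge\bP(\phi>1\text{ on }\Sigma)\ge\exp(-CR^{d-2}\log R)$. Since $\bbE W_\Sigma=1$, every event $A$ satisfies
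\begin{equation}\label{eq:ac}
\bbE\nu(A)\le\bP(A)\exp(CR^{d-2}\log R).
\end{equation}
We claim that the following three properties hold with the required probability.

(a) {\sl There are at most $R^{d-1/2}$ contacts in $\Sigma$.} Let $Z'$ be the partition function with $h=1/R$ on $\Sigma$. By Lemma \ref{lem:upper} with $\theta=1/2$, the probability of failure is at most
\[
\bbE\big(e^{-R^{d-3/2}}Z'/Z\big)^{1/2}\le\exp\big(-R^{d-3/2}/2+CR^{d-2}\log R\big).
\]

(b) {\sl At most $R^{d-1/4}$ sites $y\in\Sigma$ satisfy $|\Pi_\ell\phi(y)|\le4t$.} Otherwise some translate of $2\ell\Z^d$ contains $(2\ell)^{-d}R^{d-1/4}$ such sites. Condition $\bP$ on the field outside the cubes $B_\ell(y)$, with $y\in\Sigma$ in this translate. The sites in question are then contacts independently, each with probability at least $e^{-Ct^2}$. We fix $c_0$ so that this is at least $R^{-1/8}$. By Chernoff's bound, (a) holds and (b) fails with $\bP$-probability at most $\exp(-R^{d-1/2})$. Now use \eqref{eq:ac}.

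(c) {\sl One can write $\phi=\phi'+u$, where $|\Pi_\ell\phi'|\le1$ on $\Sigma$, $|\Pi_{B_R}\phi'|\le1$ on $B_{R/2}$, $u$ vanishes outside $B_{4R}$, and $\sum|\nabla u|^2\le\mathcal E:=R^{d-2}\log^2R$.} The conditions on $\phi'$ define a set of $\bP$-probability at least $1/2$, because the variances involved are at most $C/\ell$. By Gaussian isoperimetry \cite{B}, (c) fails with $\bP$-probability at most $e^{-\mathcal E/2}$. Use \eqref{eq:ac} again.

{\sl Step 3: there is no room for an interface.} We deduce \eqref{eq:shell} from (b) and (c). Put $T=3t$, and let $\bar u$ be $u$ truncated at $\pm T$. Since $\sum(u-\Pi_\ell u)^2\le C\ell^2\mathcal E$, at most $2R^{d-1/4}$ sites of $\Sigma$ have $|u|\le T$. An edge on which $\nabla\bar u\ne0$ either has such an endpoint or has $|\nabla u|\ge1$. So there are at most $CR^{d-1/4}$ of these edges in $\Sigma$, and by Cauchy--Schwarz
\[
\sum_\Sigma|\nabla\bar u|\le CR^{d-9/8}\log R .
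\]
The $\ell^1$ Poincar\'e inequality in $\Sigma$ shows that $\bar u$ is within $CR^{-1/8}\log R$ of a constant, on average over $\Sigma$. As $|\bar u|=T$ on most of $\Sigma$, the constant can be taken to be $sT$ for a sign $s$. Summing gradients along outward lines, we get
\[
\sum_{S_R}|\bar u-sT|\le R^{d-1-1/9},\qquad \sum_{S_R}u^2\le CR\,\mathcal E=CR^{d-1}\log^2R .
\]
Now $su\ge T-|\bar u-sT|-|u|\ind_{\{su<-T\}}$. The indicator is nonzero at no more than $R^{d-1-1/9}$ sites of $S_R$. So the last two terms have average $o(1)$ over $S_R$. The Poisson kernel from $B_{R/2}$ is at most $CR^{1-d}$, whence $s\Pi_{B_R}u\ge T-o(1)$ on $B_{R/2}$. This gives \eqref{eq:shell}.
\end{proof}

\begin{definition}\rm
A cube $V$ of side at least $20\ell$ is {\sl orderly} if every $B_{10\ell}(x)\subset V$ contains fewer than $\sqrt\ell$ defects.
\end{definition}

In each such $B_{10\ell}(x)$, the sections by coordinate hyperplanes which contain no defect all lie in one open cluster. Neighboring values of $x$ give the same cluster. We call it the {\sl main cluster} of $V$. It contains all but $\ell^{d/2}$ sites of each $B_{10\ell}(x)\subset V$. It also meets every connected subset of $V$ of diameter at least $\sqrt\ell$.

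By Proposition \ref{prop:low}, a cube of side $h^{-C}$ at distance at least $16R_*$ from $\gL^c$ is orderly except with averaged probability $e^{-\ell^c}$.

\begin{lemma}\label{lem:hole}
Let $\mu=\mu^\eta_\gL$ with $\eta\ge0$ and $B_{16R_*}(x_0)\subset\gL$. Let $\nu$ be the same measure with a hole at $x_0$. Then $\mu$ and $\nu$ have the same negligible events.
\end{lemma}

\begin{proof}
Contacts are defects. So for each $K$ there is $\kappa$ such that, under both measures, the hole contains more than $\kappa$ contacts with averaged probability at most $h^K$. Conditioned on the complementary event, the two measures are within a factor $M^{2\kappa}$ of each other.
\end{proof}

\section{Upper bounds on the height}\label{sec:high}

Set $R_j=\lfloor10L(3/2)^j\rfloor$ and $H_j=a^2(3/2)^j$ for $j\ge0$.

\begin{proposition}\label{prop:high}
For every $j\ge0$, with $R=\lfloor R_j/4\rfloor$,
\[
\bbE\sup_{|\eta|\le3H_j}\mu^\eta_{B_R}(|\phi_0|>H_j)\le e^{-cH_j^2}.
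\]
\end{proposition}

\begin{proposition}\label{prop:count}
The event $\sum_{x\in B_{7L}}\delta_x\le(1-a^{-5})\rho_*|B_{7L}|$ is negligible for $\mu^{a^2}_{B_{10L}}$.
\end{proposition}

In both proofs the measure is $\mu=\mu^H_B$ with $B=B_R$ and $a^2\le H\le2a^{-11}hR$. Let $\theta=a^{-11}$ and $Z(A)=\bE^H_B[W_B;A]$. From $\mu(A)\le\mu(A)^{\theta/2}$, Cauchy--Schwarz and Lemma \ref{lem:lower},
\begin{equation}\label{eq:LD}
(\bbE\mu(A))^2\le\bbE[Z(A)^\theta]\,\exp\big(-\theta(1-C\theta)f_*|B|\big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Let $A$ be the event and $\epsilon=a^{-5}$. Let $Z'$ be the partition function with $h$ replaced by $(1-\epsilon)h$ on $B_{7L}$. Since $h\rho_*=2f_*$, we have $Z(A)\le\exp(2\epsilon(1-\epsilon)f_*|B_{7L}|)Z'$. Note that $2\epsilon(1-\epsilon)+(1-\epsilon)^2=1-\epsilon^2$. So Lemma \ref{lem:upper} bounds the right side of \eqref{eq:LD} by $\exp(-\theta f_*(\epsilon^2|B_{7L}|-C\theta|B|))$. This is negligible, since $\theta\ll\epsilon^2$ and $h^2L^d\ge1/h$.
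\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:high}]
By FKG and symmetry it suffices to treat $\eta\equiv H:=3H_j$. Note that $H^2\gg\log R$. Fix a small constant $\epsilon$. Cover all but a fraction $o(1)$ of $B$ by $n$ disjoint cubes of side $\lceil(a^{12}h^{-2})^{1/d}\rceil$. Then $\theta f_*|B|$ is of order $an$. Since $d\ge3$, we have $n\gg H^2$ and $\theta n\gg1$.

Let $A$ be the event that a given family of at least $\epsilon n$ cubes contains no contact. On $A$ the weights in these cubes can be dropped. So Lemma \ref{lem:upper} and \eqref{eq:LD} give $\bbE\mu(A)\le e^{-c\epsilon an}$, which beats the number $2^n$ of families.

Next let $A$ be the event that $\phi$ oscillates by more than $\epsilon H$ in at least $\epsilon n$ cubes. Choose $\lceil\epsilon n\rceil$ cubes and two points $y_i,z_i$ in each, in at most $e^{Ca^2n}$ ways. The effective resistance between two points of a cube is bounded. Hence $\sum_i(\phi_{y_i}-\phi_{z_i})$ is centered with variance at most $C\epsilon n$ under $\bP^H_B$, and $\bP^H_B(A)\le e^{-c\epsilon^3H^2n}$. By Lemma \ref{lem:upper} and \eqref{eq:LD},
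\[
\bbE\mu(A)\le\big(\bP^H_B(A)e^{Can}\big)^{\theta/2}\le e^{-H^2}.
\]

Finally, by Lemma \ref{lem:wall}, $|\phi|\le2H$ on $B$ except with probability $e^{-cH^2}$. Outside these three exceptional events, the average of $|\phi|$ over $B$ is at most $C\epsilon H$. Hence $\Pi_N|\phi|(0)\le C\epsilon H$ for some $N\in[R/2,R)$. For each such $N$, condition on the field outside $B_N$ and apply Lemma \ref{lem:wall} with $\eta'=|\phi|+\epsilon H$. If $\epsilon$ is small enough, the conditional probability of $|\phi_0|>H/3$ is at most $e^{-cH^2}$. Summing over $N$ ends the proof.
\end{proof}

\section{The cavity equation}\label{sec:cavity}

In this section $B=B_{10L}$, $\lo=\mu^0_B$ and $\up=\mu^{a^2}_B$. Let $\mathcal O$ be the event that $B_{9L}$ is orderly and $|\phi|\le\ell^{1/10}$ on $B$. Under both measures, with or without a hole, $\mathcal O$ fails with averaged probability at most $e^{-\ell^c}$.

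Let $s$ be the majority sign of $\phi$ in a fixed cube $B_{10\ell}(x^*)$ with $|x^*|=\lfloor17L/2\rfloor$. On $\mathcal O$ it is the sign of the main cluster. Under $\up$ the whole of $B$ is orderly outside a negligible event, by the second case of Proposition \ref{prop:low}. The main cluster then has an open edge to the boundary. Therefore
\begin{equation}\label{eq:plus}
\{s=-1\}\text{ is negligible for }\up .
\end{equation}

\subsection{The field near one site}

Fix $x\in B_{8L}$. Call $S_n(x)$ {\sl clean} if $r\ge t$ on it and all the edges inside it are open. Let $\tau$ be the largest $n\in[\ell,2\ell]$ for which $S_n(x)$ is clean, and let
\[
\psi=\Pi_\tau r(x)=|\Pi_\tau\phi(x)|.
\]
We speak of {\sl success} if $\tau$ exists and $0<s\phi\le\ell^{1/10}$ on $S_\tau(x)$. Success occurs on $\mathcal O$. Success with $\tau=n$ is determined by the variables outside $B_n(x)$. Given these, $s\phi$ has law $\mu^r_{B_n(x)}$ inside. The next lemma describes this law.

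\begin{lemma}\label{lem:micro}
Outside a negligible set of environments, determined by the $w_y$ with $y\neq x$, the following holds for all $n\in[\ell,2\ell]$ and all $\eta$ with $t\le\eta\le\ell^{1/10}$. Let $\nu^\eta$ be $\mu^\eta_{B_n(x)}$ with $w_x$ replaced by $0$. Let $p^\eta$ be the density of $\phi_x$ under $\nu^\eta$, $\psi=\Pi_n\eta(x)$ and $\partial=\partial/\partial\eta_y$. Then, for $|z|\le1$,
\begin{align}
p^\eta(z)&=(1+O(\ell^{-1/2}))\gamma(z-\psi),& \nu^\eta(\phi_x)&=\psi+O(h^c),\label{eq:mic1}\\
\partial\log p^\eta(z)&=(-\psi/\sigma^2+O(1))\,\partial\psi,& \partial\nu^\eta(\phi_x)&=(1+O(h^c))\,\partial\psi.\label{eq:mic2}
\end{align}
The same is true in the presence of a hole.
\end{lemma}

\begin{proof}
Let $U=B_n(x)\setminus\{x\}$ and $E_0=\{\phi>1\text{ on }U\}$. Write $\bP^\eta$ for the free field in $B_n(x)$, and $\bP^{\eta,z}$ for the same field conditioned on $\phi_x=z$. Let $Z^\eta,Z^{\eta,z}$ be the corresponding expectations of $W_U$, and $\nu^\eta,\nu^{\eta,z}$ the measures tilted by $W_U$. Then
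\begin{equation}\label{eq:dens}
p^\eta(z)=\gamma_n(z-\psi)Z^{\eta,z}/Z^\eta ,
\end{equation}
where $\gamma_n$ is the Gaussian density of variance $G_{B_n}(0,0)=\sigma^2-O(1/\ell)$.

Let $\bP$ be one of the two lowest fields, $\bP^t$ or $\bP^{t,-1}$. By transience its mean is at least $ct$ on $U$. By Lemma \ref{lem:clump}, $\bP(E_0^c)\le h^{2c_1}$ for some $c_1>0$. If $\cN$ counts the sites of $U$ with $\phi\le1$, then for every fixed $\kappa$
\[
\bE[W_U;E_0^c]\le M^\kappa h^{2c_1}+\bE[W_U;\cN>\kappa].
\]
The last term has $\bbP$-mean at most $2h^{c\kappa^{1/(d+1)}}$, and $\kappa$ is arbitrary. So, outside a negligible set of environments, $\bE[W_U;E_0^c]\le h^{c_1}$ for both fields and all $n$.

By monotonicity in the boundary values, $E_0^c$ then has probability $O(h^{c_1})$ under each of $\bP^\eta$, $\nu^\eta$, $\bP^{\eta,z}$, $\nu^{\eta,z}$, for all admissible $\eta$ and $z$. On $E_0$ we have $W_U=1$. Hence $Z^\eta=\bP^\eta(E_0)/\nu^\eta(E_0)=1+O(h^{c_1})$, and $\nu^\eta$ is within $O(h^{c_1})$ of $\bP^\eta$ in total variation. By Lemma \ref{lem:wall}, their means and covariances differ by $O(h^c)$. The same holds with $(\eta,z)$ in place of $\eta$. This proves \eqref{eq:mic1}.

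If $y$ has no neighbor in $B_n(x)$, all the derivatives vanish. Otherwise let $y'$ be that neighbor. Then $\partial\log Z^\eta=\nu^\eta(\phi_{y'})-\bE^\eta\phi_{y'}=O(h^c)$, and likewise for $Z^{\eta,z}$. Also
\[
\partial\nu^\eta(\phi_x)=\Cov_{\nu^\eta}(\phi_x,\phi_{y'})=\partial\psi+O(h^c).
\]
Since $\partial\psi\ge\ell^{-C}$, these errors are $O(h^{c/2})\partial\psi$. Together with \eqref{eq:dens}, this gives \eqref{eq:mic2}.
\end{proof}

We come to the basic identity. Let $\nu$ be $\lo$ or $\up$, possibly with a hole. Let $F>0$ be a bounded function of $\phi$ which does not depend on $\phi_x$, and let $\nu_x^F$ be $\nu_x$ tilted by $F$. Put
\[
q_0=\nu_x(\delta_x),\qquad q=\nu^F_x(\delta_x),\qquad \dot q=\nu^F_x(-s\,\delta_x\Delta\phi_x).
\]
Under $\nu^F_x$, the variable $\phi_x$ is conditionally Gaussian with $\Delta\phi_x$ centered. Therefore
\begin{equation}\label{eq:cavity}
\nu(F)=\nu_x(F)\frac{1+w_xq}{1+w_xq_0},\qquad
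\nu(-Fs\Delta\phi_x)=\nu_x(F)\frac{w_x\dot q}{1+w_xq_0}.
\end{equation}
The quantities $q_0,q,\dot q$ do not depend on $w_x$. To evaluate $\dot q$ we use the integration by parts formula
\begin{equation}\label{eq:ibp}
\nu^\eta(-\delta_x\Delta\phi_x)=p^\eta(-1)-p^\eta(1).
\end{equation}
By \eqref{eq:mic1} this equals $(1+O(\ell^{-1/2}))\rho'(\psi)$.

We also record some elementary properties of $\rho$. On $[t,\infty)$ the functions $\rho$ and $|\rho'|$ are decreasing and convex, and $\rho'(z)/\rho(z)=-z/\sigma^2+O(1)$. Moreover $|\rho'(z)|=\gamma(z-1)(1-e^{-2z/\sigma^2})$ is log-concave. It follows that $|\rho'|$ is an increasing concave function of $\rho$.

\subsection{Local averages}

\begin{proposition}\label{prop:level}
Let $n\in[\ell,2\ell]$ and $X=\Pi_n\phi(x_0)$.
\begin{enumerate}
\item For $x_0\in B_{7L}$, the event $|X|\le a-2a^{-31}$ is negligible for $\lo$ and for $\up$.
\item For $x_0\in B_{5L}$, the event $|X|\ge a+2a^{-2}$ is negligible for $\up$.
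\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:hole} we may work with the measure $\nu$ which has a hole at $x_0$. Suppose that, for some fixed $K\ge1$ and arbitrarily small $h$, the event has averaged probability at least $h^K$. Implicit constants in this proof may depend on $K$.

{\sl Step 1: a tilted measure.} Let $\chi$ be the continuous function with values in $[0,1]$ which is affine between the two thresholds below and constant elsewhere.
\begin{itemize}
\item In case (1), $\chi=1$ below $a-2a^{-31}$ and $\chi=0$ above $a-a^{-31}$. We take $\theta=a^{-32}$.
\item In case (2), $\chi=0$ below $a+a^{-2}$ and $\chi=1$ above $a+2a^{-2}$. We take $\theta=1$.
\end{itemize}
Define
\[
F=h^{-2K\chi(|X|)/\theta},\qquad \Xi=\bbE\,\nu(F)^\theta,\qquad
E^*[\,\cdot\,]=\Xi^{-1}\bbE\big[\nu(F)^{\theta-1}\nu(F\,\cdot\,)\big].
\]
Our assumption gives $\Xi\ge h^{-K}$. Since $F\ge1$, the probability $P^*$ associated with $E^*$ satisfies
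\begin{equation}\label{eq:forced}
P^*(\chi(|X|)=0)\le\Xi^{-1}\le h^K.
\end{equation}
The environment is tilted by at most $h^{-2K}$, so negligible sets of environments remain negligible. The field is tilted by at most $e^{a^C}$, so its second moments remain bounded by powers of $a$. We shall contradict \eqref{eq:forced} by studying $u(x)=E^*[s\phi_x]$.

For $x$ in the hole, integration by parts gives $-\Delta u(x)=E^*[s\,\partial\log F/\partial\phi_x]$. So, with $\pi_n$ the Poisson kernel of $B_n$ seen from its center,
\begin{equation}\label{eq:inhole}
|\Delta u(x)|\le a^C\pi_n(x-x_0).
\end{equation}

Let now $x\in B_{8L}$ lie outside the hole. Then $F$ and $s$ do not depend on the field in $B_{2\ell}(x)$. Call $\go$ typical if Lemma \ref{lem:micro} applies at $x$ and $\nu_x(\mathcal O^c)\le e^{-\ell^c}$. For a suitable $c$, the other environments form a negligible set. Let
\[
\widetilde\bbE[\,\cdot\,]=\Xi^{-1}\bbE[\nu_x(F)^\theta\ind_{\{\go\text{ typical}\}}\,\cdot\,].
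\]
Let $\langle\cdot\rangle$ be the expectation under $\nu^F_x$ conditioned on success. Put $Q=\langle\rho(\psi)\rangle$ and $\dot Q=\langle|\rho'(\psi)|\rangle$, and let $Q_0$ be defined as $Q$ with $F$ replaced by $1$.

For typical $\go$, \eqref{eq:mic1} and \eqref{eq:ibp} show that $q$, $q_0$, $-\dot q$ equal $Q$, $Q_0$, $\dot Q$ respectively, up to factors $1+O(\ell^{-1/2})$ and additive errors $O(h^5)$. All of them are $O(h^c)$, since $\psi\ge t$. By \eqref{eq:cavity},
\[
-\Delta u(x)=\Xi^{-1}\bbE\left[\nu_x(F)^\theta\,\dot q\,\frac{w_x}{(1+w_xq)^{1-\theta}(1+w_xq_0)^\theta}\right].
\]
For typical $\go$, the mean of the fraction over $w_x$ is
\[
(1+O(h))h-(1+O(h^c))\,v\,((1-\theta)q+\theta q_0).
\]
We conclude that $\widetilde\bbE1=1+O(h^c)$ and
\begin{equation}\label{eq:u}
u(x)=\widetilde\bbE\langle\psi\rangle+O(h^c),\qquad -\Delta u(x)=\widetilde\bbE\Phi+O(h^5),
\end{equation}
where, for some $e_1,e_2=O(\ell^{-1/2})$,
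\begin{equation}\label{eq:Phi}
\Phi=(1+e_1)\,\dot Q\,\big[(1+e_2)v((1-\theta)Q+\theta Q_0)-h\big].
\end{equation}

{\sl Step 2: proof of (1).} Put $v_1=(1-2\theta)v$ and define $a_1$ by $v_1\rho(a_1)=h$. Then $a-\theta\le a_1\le a$. The bracket in \eqref{eq:Phi} is at least $v_1(Q-\rho(a_1))$. We claim that
\begin{equation}\label{eq:tangent}
\dot Q\,(Q-\rho(a_1))\ge\rho'(a_1)^2(a_1-\langle\psi\rangle).
\end{equation}
By convexity, $Q-\rho(a_1)\ge|\rho'(a_1)|(a_1-\langle\psi\rangle)$. If $\langle\psi\rangle\le a_1$, then $\dot Q\ge|\rho'(a_1)|$ by convexity of $|\rho'|$, and the claim follows. If $Q\le\rho(a_1)$, then $\dot Q\le|\rho'(a_1)|$ because $|\rho'|$ is an increasing concave function of $\rho$, and the claim follows again. In the remaining case the left side of \eqref{eq:tangent} is positive and the right side is negative.

Let $m_1^2=v_1\rho'(a_1)^2\sim m^2$ and $a_2=a_1-\ell^{-1/3}$. Since $\psi\le\ell^{1/10}$, \eqref{eq:u}--\eqref{eq:tangent} give
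\[
(m_1^2-\Delta)(u-a_2)\ge0\quad\text{in $B_{8L}$, outside the hole.}
\]
In the hole the left side is at least $-a^C\pi_n(\cdot-x_0)-h$, by \eqref{eq:inhole}. On $S_{8L}$ we have $|u|\le a^C$. The maximum principle and \eqref{eq:green} give, in the hole,
\[
u\ge a_2-a^C\ell^{2-d}-Ch\ell^d-a^Ce^{-cmL}\ge a-2a^{-32}.
\]
Hence $E^*|X|\ge\Pi_nu(x_0)\ge a-2a^{-32}$. But \eqref{eq:forced} implies $E^*|X|\le a-a^{-31}+h^{1/3}$, a contradiction.

{\sl Step 3: proof of (2).} Now $F\le h^{-2K}$, so all negligible events remain negligible after tilting. By (1), Lemma \ref{lem:hole} and Lemma \ref{lem:wall}, for $x\in B_{7L}$ we may assume
\[
a-2a^{-31}\le\psi\le2a^2 ,
\]
up to negligible errors. Then $Q_0\le(1+Ca^{-30})\rho_*$ and $\dot Q\le Cah$. By \eqref{eq:u} and \eqref{eq:Phi},
\begin{equation}\label{eq:subh}
-\Delta u\le Ca^{-29}h^2\le Ca^{-3}L^{-2}\quad\text{in $B_{7L}$, outside the hole.}
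\end{equation}
In the same range of $\psi$,
\[
(\psi-a)_+\le Ca^2\big(1+Ca^{-30}-\rho(\psi)/\rho_*\big),
\]
because $\rho(\psi)\le\rho_*e^{-(\psi-a)}$ for $\psi\ge a$. Moreover, outside the hole,
\[
E^*\delta_x=\Xi^{-1}\bbE\Big[\nu_x(F)\,q\,\frac{1+w_x}{1+w_xq_0}\Big]=(1+O(\ell^{-1/2}))\widetilde\bbE Q+O(h^5).
\]
Therefore $(u(x)-a)_+\le Ca^2(1+Ca^{-30}-E^*\delta_x/\rho_*)$ there. We sum over $x$ and use Proposition \ref{prop:count}. The hole is too small to matter, and we find
\[
\sum_{x\in B_{7L}}(u(x)-a)_+\le Ca^{-3}L^d .
\]
Thus $\Pi_Nu(x_0)\le a+Ca^{-3}$ for some $N\in[L,2L)$. By \eqref{eq:inhole}, \eqref{eq:subh} and \eqref{eq:green},
\[
\Pi_nu(x_0)-\Pi_Nu(x_0)=\sum_y(G_{B_N}-G_{B_n})(0,y)\,(-\Delta u)(x_0+y)\le Ca^{-3}.
\]
So $E^*[sX]\le a+Ca^{-3}$. On $\mathcal O$, at most $\ell^{d/2}$ sites of $S_n(x_0)$ have sign $-s$, so $sX>-1$. Hence \eqref{eq:forced} implies $E^*[sX]\ge a+a^{-2}-h^{1/3}$, a contradiction.
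\end{proof}

\subsection{The linear response}

\begin{proposition}\label{prop:response}
Let $x,y\in B_{4L}$, and let $e$ be an edge at $x$.
\begin{enumerate}
\item $\bbE[\up(r_x+\bb_e)-\lo(r_x+\bb_e)]$ is negligible.
\item For all $\epsilon\in(0,1)$ and $K$, if $h$ is small enough,
\[
(1-\epsilon)\cG_{(1+\epsilon)m}(x-y)-h^K\le\bbE\Cov_{\up}(\phi_x,\phi_y)\le(1+\epsilon)\cG_{(1-\epsilon)m}(x-y)+h^K.
\]
\item $\bbE\up(\phi_0)=a+o(1)$ and $\bbE\up(\phi_0>0)\to1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Item (3) follows from \eqref{eq:plus}, \eqref{eq:mic1}, Proposition \ref{prop:level}, and Proposition \ref{prop:low} with $n=1$.

We prove (1) and (2) together. For (1) let $(\mu,\mu')=(\lo,\up)$. For (2) let $\mu=\up$, and let $\mu'$ be $\up$ tilted by $e^{J\phi_y}$ with $J=h^{K+1}$. Events negligible for $\up$ are negligible for $\mu'$. Primes refer to $\mu'$, and we put
\[
u(x)=\bbE[\mu'(s\phi_x)-\mu(s\phi_x)].
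\]
Let $x\in B_{5L}$, with $|x-y|>2\ell$ in case (2). We couple $\mu_x$ and $\mu'_x$ by revealing $\cF_{B_n(x)}$ for $n=2\ell,2\ell-1,\dots,\ell$. By Lemma \ref{lem:mono} this can be done so that $(r,\bb)\le(r',\bb')$ at each step. Stop at the first sphere which is clean for the lower configuration. It is clean for the upper one too. Inside it each field, multiplied by its sign on the sphere, has conditional law $\nu^r$ or $\nu^{r'}$. That sign equals $s$ outside a negligible event.

Let $\psi,\psi'$ be the harmonic averages of $r,r'$ on this sphere. Let $A$ be the event that the sphere exists, that $r'\le\ell^{1/10}$ on it, and that
\[
a-2a^{-2}\le\psi\le\psi'\le a+2a^{-2}.
\]
By Proposition \ref{prop:level}, $A^c$ is negligible. Let $\cD=E[\psi'-\psi;A]\ge0$, a function of the environment outside $x$. Take $F=1$ in the definitions of $q$ and $\dot q$. Outside a negligible set of environments,
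\[
q,\,q'=(1+O(1/a))\rho_*,\qquad \dot q,\,\dot q'=(1+O(1/a))\rho'(a).
\]
Integrate \eqref{eq:mic2} along the segment from $r$ to $r'$, and use \eqref{eq:ibp}. Up to terms negligible in $L^1(\bbP)$,
\begin{gather*}
q'-q=(1+O(1/a))\rho'(a)\cD,\qquad \dot q'-\dot q=O(a^2h)\cD,\\
(\mu'_x-\mu_x)(s\phi_x)=(1+O(h^c))\cD,\qquad (\mu'_x-\mu_x)(s\phi_x\delta_x)=O(ah)\cD .
\end{gather*}
Reinserting the weight at $x$ gives $u(x)=(1+O(h^c))\bbE\cD$, up to a negligible term.

Let $\Psi(q)=\bbE[w_0/(1+w_0q)]$. For $q=(1+O(1/a))\rho_*$ we have $\Psi(q)=O(h/a)$ and $\frac{d}{dq}\Psi(q)=-v+O(h)$. By \eqref{eq:cavity}, again up to a negligible term,
\[
-\Delta u(x)=\bbE\big[(\Psi(q')-\Psi(q))\dot q+\Psi(q')(\dot q'-\dot q)\big]=-(1+O(1/a))\,v\rho'(a)^2\,\bbE\cD .
\]
So there are numbers $m(x)=(1+o(1))m$, uniformly in $x$, such that
\begin{equation}\label{eq:linear}
(m(x)^2-\Delta)u(x)\ \text{ is negligible.}
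\end{equation}

In case (1), the maximum principle in $B_{5L}$ shows that $u$, and hence $\bbE\cD$, is negligible on $B_{4L}$. Now $\psi'-\psi\ge\ell^{-C}\sum(r'-r)$, the sum running over the sites of the sphere adjacent to its interior. The total variation distance between $\nu^r$ and $\nu^{r'}$ is at most $\ell^C$ times the same sum. Thus the laws of $s\phi$ on $B_2(x)$ under $\mu_x$ and $\mu'_x$ are at negligible mean distance in total variation. Reinserting the bounded weight at $x$ preserves this, and (1) follows.

In case (2) it remains to consider $|x-y|\le2\ell$. The identity \eqref{eq:cavity} holds for $\mu'$ with $-\Delta\phi_x-J\ind_{\{x=y\}}$ in place of $-\Delta\phi_x$. The density $d\mu'_x/d\mu_x$ is within $Ja^C$ of $1$ in $L^4(\mu_x)$, and $\bbE q\le Ch$. By H\"older's inequality, $\bbE|q'-q|$ and $\bbE|\dot q'-\dot q|$ are $O(Jh^{1/3})$, and $|u|\le Ja^C$. For these $x$, with $m(x)=m$, we obtain
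\[
(m(x)^2-\Delta)u(x)=J\big(\ind_{\{x=y\}}+O(h^{1/3})\big).
\]
On $B_{4L+3\ell}$, the Dirichlet Green function of $m(\cdot)^2-\Delta$ in $B_{5L}$ lies between $\cG_{(1+\epsilon)m}$ and $\cG_{(1-\epsilon)m}$, up to negligible terms. It changes by a factor at most $\ell^C$ when its pole moves by $2\ell$. So the $O(h^{1/3})$ terms cause a relative error $o(1)$. Finally, by \eqref{eq:plus} and Taylor's formula, $u(x)/J=\bbE\Cov_{\up}(\phi_x,\phi_y)+O(Ja^C)$. This proves (2).
\end{proof}

\section{Upper bounds on the probability of long chains of links}\label{sec:long}

We now pass to arbitrary distances and prove the three theorems.

\subsection{Bad sites}

Take two independent copies $(r^i,\bb^i)$, $i=1,2$, with the same $\go$. Their volumes and nonnegative boundary conditions may differ. Give each copy a family of IID fair signs $\{\varsigma_y\}$. If $\mathcal K$ is the open cluster of $y$, set
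\[
\hat\phi_y=\begin{cases}r_y&\text{if $\mathcal K$ has diameter at least $\ell$,}\\ \varsigma_{\min\mathcal K}\,r_y&\text{otherwise,}\end{cases}
\]
the minimum being lexicographic. Thus $\hat\phi$ is a local function of $(r,\bb,\varsigma)$. We attach an independent uniform variable to each edge, and use these variables to build the links of every pair of fields considered below.

\begin{definition}\rm
A site $z$ is {\sl good} if $B_{3L}(z)$ is orderly in both copies and contains no path of $(\hat\phi^1,\hat\phi^2)$-links of diameter at least $L$. Otherwise $z$ is {\sl bad}.
\end{definition}

Let $L_0=0$ and $L_{j+1}=2L_j+3R_j$, so that $L_j\le60L2^j$. For a cube $V$ of diameter $L_j$, let $D$ be the set of sites at distance less than $R_j$ from $V$. Let $\mathcal X(V)$ be the event that $V$ contains a $*$-connected set of bad sites of diameter $L_j$. Here $*$-neighbors are sites at sup distance one. Let $p_j$ be the supremum of the conditional probability of $\mathcal X(V)$ given $\cF_D$ in both copies, over all boundary data with $r^1,r^2\le H_j$ on $\partial D$. By Lemma \ref{lem:mono}, $p_j$ is a function of $\go|_D$.

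\begin{lemma}\label{lem:base}
There is $\iota(\go)$, with negligible mean, such that the following holds. Given $\cF_{B_{10L}}$, and provided $r\le a^2$ on $\partial B_{10L}$, one can couple $\hat\phi$ with a field $\phi'$ of law $\up$ so that
\[
P\Big(\max_{B_{3L}}|\hat\phi-\phi'|>\iota\Big)\le\iota .
\]
Moreover $\bbE p_0$ is negligible.
\end{lemma}

\begin{proof}
The conditional law of $(r,\bb)$ lies between $\lo$ and $\up$. Couple it monotonically with $(r',\bb')$ of law $\up$, using the same signs $\varsigma$. The mean of $\sum_{B_{4L}}(r'-r)+\sum_{B_{4L}}(\bb'-\bb)$ is at most the corresponding difference between $\up$ and $\lo$. This has negligible average, by Proposition \ref{prop:response}(1). Build $\phi'$ by giving each cluster $\mathcal K$ not attached to the boundary the sign $\varsigma_{\min\mathcal K}$. As in \eqref{eq:plus}, $\phi'=\hat\phi'$ on $B_{3L}$ outside a negligible event. The first claim follows from Markov's inequality.

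Apply this coupling to both copies. The probability of a link is a locally Lipschitz function of the fields. So it suffices to bound the probability that $x\leftrightarrow y$, for $x,y\in B_{3L}$ with $|x-y|\ge L$, when both fields have law $\up$. The variable $Y_x$ has a bounded density. By \eqref{eq:cov2}, for all $\epsilon>0$,
\[
P(x\leftrightarrow y)\le C\epsilon+2\epsilon^{-2}\Cov_{\up}(\phi_x,\phi_y).
\]
The mean of this covariance is negligible, by Proposition \ref{prop:response}(2). Lastly, the conditional probability that $B_{3L}$ is not orderly is at most its probability under $\lo$.
\end{proof}

\begin{proposition}\label{prop:renorm}
For every $K$, if $h$ is small enough, then $\bbE p_j\le h^{K2^j}$ for all $j\ge0$.
\end{proposition}

\begin{proof}
We use scales of ratio close to $2$, as in \cite{PT}. Let $V$ have diameter $L_{j+1}$. On $\mathcal X(V)$ a $*$-path of bad sites joins two opposite faces of $V$. Its initial and final pieces realize $\mathcal X(V')$ and $\mathcal X(V'')$ for two cubes $V',V''\subset V$ of diameter $L_j$, at distance at least $3R_j$. The corresponding domains $D',D''$ and their boundaries are disjoint.

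By Lemmas \ref{lem:mono} and \ref{lem:wall}, $r^i\le2H_{j+1}=3H_j$ throughout $D$, except with probability $e^{-cH_j^2}$. By Proposition \ref{prop:high}, $r^i\le H_j$ at all sites within distance $R_j$ of $V$, except with averaged probability $e^{-cH_j^2}$. Both bounds are uniform in the boundary data.

Condition successively on the variables outside $D'$ and outside $D''$. The probability that $\mathcal X(V')$ and $\mathcal X(V'')$ both occur, with $r^i\le H_j$ on the two boundaries, is at most a product of two independent copies of $p_j$. Therefore
\[
\bbE p_{j+1}\le(L_{j+1}+1)^{2d}(\bbE p_j)^2+e^{-cH_j^2}.
\]
For $C$ large, $y_j=(CL2^j)^{2d}\,\bbE p_j$ satisfies $y_{j+1}\le\frac12y_j^2+\frac12\exp(-ca^4(9/4)^j)$. Since $y_0$ is negligible and $a^4\gg|\log h|$, induction gives $y_j\le h^{K2^j}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:phases}}

For a cube $\gL$, call {\sl giant} the open cluster of largest diameter among those which meet the concentric cube of half the size, ties being broken by a fixed rule. From now on $s$ denotes the sign of the giant, and $\hat\mu^\alpha_\gL$ is the law of $s\phi$ under $\mu^\alpha_\gL$. We realize $\phi$ by giving every other cluster $\mathcal K$, unless it is attached to the boundary, the sign $s\varsigma_{\min\mathcal K}$.

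{\sl Construction of $\mu^+$.} Fix $h$ and constants $\alpha_1,\alpha_2\ge0$. Let $N$ be large and $n=\lceil N^{3/4}\rceil$. Let the two copies have laws $\mu^{\alpha_i}_{\gL_i}$, for cubes $B_N\subset\gL_i\subset B_{N+\sqrt N}$. Take the largest $j$ with $L_j\le\sqrt N$. Then $H_j\ge N^{1/4}$. By Lemma \ref{lem:wall} and Proposition \ref{prop:renorm}, all $*$-clusters of bad sites in $B_{N-n}$ have diameter less than $\sqrt N$, except with averaged probability $\exp(-N^{1/3})$.

Assume this event. Lemma \ref{lem:geom} gives a component of good sites which meets every long path in $B_{N-n}$. In each copy, the cubes $B_{3L}(z)$ with $z$ in this component share their main cluster. This cluster meets every path in $B_{N-n}$ of diameter $2\sqrt N$, so it is the giant. Hence $s^i\phi^i=\hat\phi^i$ on $B_{2L}(z)$ for all these $z$. It follows that $B_{N-n}$ contains no path of $(s^1\phi^1,s^2\phi^2)$-links of diameter $2\sqrt N$.

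On the same event, $s^i$ can be read from the field in a fixed cube of side $\lfloor n/2\rfloor$ inside $B_{N-n}\setminus B_{N-2n}$. Indeed it is the sign of a connected set of constant sign with largest diameter in that cube. If $\tilde s^i$ is defined by this rule, then $\tilde s^i\phi^i$ is Gibbs in $B_{N-2n}$. By \eqref{eq:tv}, the total variation distance on $B_{N-3n}$ satisfies
\begin{equation}\label{eq:cauchy}
\bbE\big\|\hat\mu^{\alpha_1}_{\gL_1}-\hat\mu^{\alpha_2}_{\gL_2}\big\|_{B_{N-3n}}\le3\exp(-N^{1/3}).
\end{equation}
This is summable in $N$. Hence $\hat\mu^\alpha_{B_N}$ converges almost surely, locally in total variation, to a Gibbs state $\mu^+$. The limit depends neither on $\alpha$ nor on the center of the cubes, so it is translation covariant. In addition $\|\hat\mu^\alpha_{B_N}-\mu^+\|_{B_{N-3n}}\to0$ almost surely.

For $\alpha=0$, $s$ is a fair sign independent of $s\phi$, by symmetry. This gives the local convergence in (1).

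{\sl Positive boundary conditions.} Let $\alpha>0$. We show that the giant is attached to the boundary. Only one copy is needed. Call a site $z$ with $|z|\le N-4L$ disorderly if $B_{3L}(z)$ is not orderly. By Lemma \ref{lem:mono}, Proposition \ref{prop:low} and the independence of the charges, $k$ sites at mutual distance at least $10L$ are all disorderly with averaged probability at most $\epsilon_h^k$, where $\epsilon_h$ is negligible. A Peierls count shows that all $*$-clusters of disorderly sites have diameter less than $\sqrt N$, except with probability $\exp(-N^{1/3})$.

On this event, apply Lemma \ref{lem:geom} to segments lying in a face of $\{|z|\le N-4L\}$. We find at least $N^{1/3}$ sites in a face of $S_{N-L}$ which belong to the giant and have $r\ge t$. These sites are determined by $(r,\bb)$ in $\{|z|\le N-L\}$. From each of them draw the straight segment to $S_N$. By Lemma \ref{lem:mono}, given that data and the preceding segments, each segment is open with probability at least some $p(\alpha,h)>0$. So $\bbE\mu^\alpha_{B_N}(s=-1)$ is summable in $N$. This gives the local convergence in (2).

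{\sl Remaining assertions.} These rely on the estimates of the next subsection, which use only the construction above. By Theorem \ref{th:local}, the $\mu^+$-variance of $\mathcal M_N$ has mean $O(N^{-d})$, so it tends to zero almost surely. By the ergodic theorem, $\mu^+(\mathcal M_N)\to\varrho(h)$. Together with the convergence in total variation on $B_{N-3n}$, this gives the limits of $\mathcal M_N$. By \eqref{eq:cov} and \eqref{eq:arm}, $\mu^+$ is almost surely tail trivial, hence extremal. The asymptotics of $\varrho(h)$ and $\bbE\mu^+(\phi_0)$ follow from Proposition \ref{prop:response}(3) and the coupling with $\up$ given below. Finally $\varrho(h)<1$ because $\mu^+$ is Gibbs. \qed

\subsection{Proof of Theorems \ref{th:mass} and \ref{th:local}}

Let both copies have law $\mu^0_{B_N}$, with $N$ large. Let $k$ be the last index with $R_k\le N^{2/3}$. Proposition \ref{prop:high} bounds the averaged probability of $|\phi_x|>H_j$ by $e^{-cH_j^2}$, plus the probability that $|\phi|>H_{j+1}$ somewhere on the sphere of radius $\lfloor R_j/4\rfloor$ around $x$. Iterate up to the index $k$, where Lemma \ref{lem:wall} applies. For $x\in B_{3N/4}$ and $j\le k$ we get
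\begin{equation}\label{eq:tails}
\bbE\mu^0_{B_N}(|\phi_x|>H_j)\le\sum_{i=j}^k(R_j\cdots R_{i-1})^de^{-cH_i^2}\le e^{-cH_j^2/2}.
\end{equation}
In particular every moment of $\phi_0$ under $\bbE\mu^+$ is bounded by a power of $a$.

For $L\le n\le N/2$, let $\mathcal A_n$ be the event that all $*$-clusters of bad sites in $B_n$ have diameter less than $n/10$. The largest $j$ with $L_j\le n/10$ satisfies $2^j\ge n/(1200L)$. So Proposition \ref{prop:renorm} and \eqref{eq:tails} give, for every $K$ and small enough $h$,
\[
\bbE P\Big(\bigcup_{n\le n'\le N/2}\mathcal A_{n'}^c\Big)\le h^{Kn/L}.
\]
Suppose that all these $\mathcal A_{n'}$ occur, as well as the event used for \eqref{eq:cauchy}. The components given by Lemma \ref{lem:geom} in the cubes $B_{n'}$ are then nested. So $s^i\phi^i=\hat\phi^i$ on $B_{2L}(z)$ for every $z$ in the component of $B_n$. A path of links from $0$ to $S_n$ would meet such a $z$, which is impossible since $z$ is good. Letting $N\to\infty$, we obtain for two independent samples of $\mu^+$
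\begin{equation}\label{eq:arm}
\bbE P(0\leftrightarrow S_n)\le h^{Kn/L},\qquad n\ge L.
\end{equation}
Note that $hL=o(|\log h|^7)$. Theorem \ref{th:local} is therefore trivial at distances less than $L$. At larger distances it follows from \eqref{eq:cov} and \eqref{eq:arm}.

For $|x|\ge L$, \eqref{eq:cov}, \eqref{eq:tails}, \eqref{eq:arm} and Cauchy--Schwarz give $0\le\mathcal C_h(x)\le a^Ch^{K|x|/2L}$ for every $K$. Also $\cG_m(x)\le Ce^{-cm|x|}\le\mathcal R(x)$ there. So \eqref{eq:main} holds in this range.

Finally, outside a negligible event, all sites of $B_L$ are good and all the $\mathcal A_{n'}$ occur. Then $s\phi=\hat\phi$ on $B_{2L}$. Combine this with \eqref{eq:tails} for $j=0$ and Lemma \ref{lem:base}, and let $N\to\infty$. We find that $\mu^+$ and $\up$ can be coupled so that the two fields differ on $B_{2L}$ by a negligible amount, outside a negligible event. By the moment bounds, $\mathcal C_h(x)-\bbE\Cov_{\up}(\phi_0,\phi_x)$ is negligible for $|x|<L$. Proposition \ref{prop:response}(2) now gives \eqref{eq:main}. \qed

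\appendix

\section{Some technical facts on Gaussian fields and on $\Z^d$}

We have used the following standard estimates for $d\ge3$; see \cite{LL} for background. One has $G(0,x)\le C(1+|x|)^{2-d}$. The Poisson kernel of $B_n$ seen from $B_{n/2}$ is at most $Cn^{1-d}$. The kernel $\pi_n$ seen from the center is at least $n^{-C}$ wherever it is nonzero, by a Harnack chain. For all $x$,
\begin{equation}\label{eq:green}
G(0,x)-G_{B_n}(0,x)=\sum_y\pi_n(y)G(y,x)\le Cn^{2-d}.
\end{equation}
The effective resistance between two sites of a cube, computed inside the cube, is bounded by a constant.

\begin{lemma}\label{lem:clump}
Let $\zeta$ be a centered Gaussian field whose covariance is at most $G$ as a quadratic form. Let $|A|\le C\ell^d$ and $c_2>0$. There is $c>0$ such that, for $1\le n\le\ell$ and small $h$,
\[
P\big(\zeta_y\le-c_2a\text{ for at least $n$ sites }y\in A\big)\le h^{c\,n^{1/(d+1)}} .
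\]
\end{lemma}

\begin{proof}
Among $n$ sites one can choose greedily $j\ge cn^{1/(d+1)}$ sites at mutual distance at least $j$. The sum of $\zeta$ over them has variance at most $Cj+Cj^2j^{2-d}\le Cj$. The probability is thus at most $(|A|e^{-ca^2})^j$, and $|A|=h^{-o(1)}$.
\end{proof}

\begin{lemma}\label{lem:geom}
Let the sites of a cube $V$ of diameter at least $3n$ be declared good or bad. Suppose that every $*$-connected set of bad sites has diameter less than $n$. Then there is a unique connected component of good sites of diameter at least $n$, and it meets every connected subset of $V$ of diameter at least $n$.
\end{lemma}

\begin{proof}
Let $A,A'\subset V$ be connected sets of diameter at least $n$. A minimal set of sites meeting every path from $A$ to $A'$ in $V$ is $*$-connected \cite{Ti}. If it consisted of bad sites, it would lie in a cube of diameter less than $n$. Removing that cube leaves $V$ connected and covers neither $A$ nor $A'$, a contradiction. So a path of good sites joins $A$ to $A'$. Apply this first to two opposite faces, and then with $A$ equal to the component so obtained.
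\end{proof}

\section{Technical estimates on the partition function}

The first lemma is a fractional moment version of the universal upper bound of Giacomin and Lacoin \cite{GL2}.

\begin{lemma}\label{lem:upper}
Let $\mathbf Q$ be a finite measure on fields, of mass $|\mathbf Q|$, which does not depend on $\go$. Let $\theta\in(0,1/2]$, and let the parameter $h$ take a small value $h_x\ge0$ at each $x\in A$. Then
\[
\bbE\big[\mathbf Q(W_A)^\theta\big]\le|\mathbf Q|^\theta\exp\Big(\sum_{x\in A}\frac{\theta h_x^2(1+Ch_x)}{2v(1-\theta)}\Big).
\]
\end{lemma}

\begin{proof}
Inserting the weights one at a time gives $\mathbf Q(W_A)=|\mathbf Q|\prod_x(1+w_xq_x)$, where $q_x\in[0,1]$ depends only on the earlier weights. The function $q\mapsto\bbE(1+w_xq)^\theta$ is concave and equals $1$ at $0$. Its derivative is $\theta[h_x-(1-\theta)vq+O(h_x^2+q^2)]$. So its maximum is at most $1+\theta h_x^2(1+Ch_x)/(2v(1-\theta))$.
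\end{proof}

For the matching lower bound we follow the strategy of \cite{GL2}: move the field to height $a$, and split it into a part of small variance and a part of finite range. We need a negative moment, in boxes not much larger than $1/h$, so we give a complete proof.

\begin{lemma}\label{lem:lower}
Let $B=B_R$, $a^2\le H\le2a^{-11}hR$ and $\theta=a^{-11}$. Then
\[
\bbE\big[(Z^H_B)^{-\theta}\big]\le\exp\big(-\theta(1-C\theta)f_*|B|\big).
\]
\end{lemma}

\begin{proof}
{\sl Step 1: decomposition.} Let $g(x)=\max(a,H-h\operatorname{dist}(x,B^c))$. It equals $a$ on the {\sl bulk}, the set of sites at distance at least $H/h$ from $B^c$. The rest of $B$ has at most $C\theta|B|$ sites. We have $\sum|\nabla g|^2\le C\theta h^2|B|$ and $|\Delta g|\le Ch$.

For $z\in\{1,\dots,\ell\}^d$, let $T_z$ be the grid of sites $x$ such that $x_i\equiv z_i$ modulo $\ell$ for some $i$. In the spirit of \cite{BGM}, put $\Gamma=\ell^{-d}\sum_zG_{B\setminus T_z}$. Then $\Gamma$ and $G_B-\Gamma$ are covariances, and $\Gamma(x,y)=0$ for $|x-y|\ge\ell$. Moreover
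\[
(G_B-\Gamma)(x,x)\le C\ell^{-d}\sum_z(1+\operatorname{dist}(x,T_z))^{2-d}\le C\ell^{-1}\log\ell .
\]
Write the centered field as $\zeta+\varphi$, with independent terms of covariances $\Gamma$ and $G_B-\Gamma$. By \v Sid\'ak's inequality \cite{Si}, the event $\mathcal S=\{\max_B|\varphi|\le\ell^{-1/4}\}$ has probability at least $\prod_xP(|\varphi_x|\le\ell^{-1/4})\ge e^{-h^3|B|}$.

Apply the Cameron--Martin formula to move the mean from $H$ to $g$, and once more to absorb the factor $\exp(\sum\zeta_x\Delta g(x))$. This gives
\[
Z^H_B\ge e^{-\frac12\sum|\nabla g|^2}E\Big[\ind_{\mathcal S}\,e^{\sum\varphi_x\Delta g(x)}Z_\varphi\Big],\qquad
Z_\varphi=E_\zeta\, W_B(g+\varphi+\Gamma\Delta g+\zeta).
\]
By symmetry, $E[\ind_{\mathcal S}e^{\sum\varphi_x\Delta g(x)}]\ge P(\mathcal S)$. By convexity of $z\mapsto z^{-\theta}$, it suffices to prove the bound of the lemma for $Z_\varphi$, uniformly over $\varphi\in\mathcal S$.

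{\sl Step 2: contact probabilities.} Fix $\varphi\in\mathcal S$; probabilities now refer to $\zeta$. The field has mean $g+O(\ell^{-1/4})$. Hence $P(\delta_x=1)$ is at most $2\rho_*$ everywhere, and equals $(1+O(\ell^{-1/5}))\rho_*$ in the bulk. For $x\ne y$ we have $\operatorname{Var}(\zeta_x+\zeta_y)\le(4-c)\sigma^2$, so $P(\delta_x=\delta_y=1)\le h^{1+c}$.

Partition $B$ into the traces $I$ of a tiling by cubes of side $\ell$, and let $\cN_I$ be the number of contacts in $I$. Two families of blocks, such that no block of one is equal or $*$-adjacent to a block of the other, are independent. By Lemma \ref{lem:clump} we can fix $\kappa$ such that $P(\cN_I>\kappa)\le h^3$.

{\sl Step 3: dilute contacts.} For $A\subset B$ and a family $\mathcal I$ of blocks, put
\[
X_I=\ind_{\{\cN_I\le\kappa\}}W_{A\cap I},\qquad Z_A(\mathcal I)=E\prod_{I\in\mathcal I}X_I .
\]
Write $Z_A$ when $\mathcal I$ consists of all the blocks. Note that $0\le X_I\le M^\kappa$, and that $X_I=1$ if $\cN_I=0$. We claim that, for every $\go$ and $I\notin\mathcal I$,
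\begin{equation}\label{eq:ratio}
Z_A(\mathcal I\cup\{I\})/Z_A(\mathcal I)=1+O(\ell^dh).
\end{equation}
This follows by the induction on $|\mathcal I|$ familiar from the Lov\'asz local lemma. Let $\mathcal I'$ be $\mathcal I$ without the $*$-neighbors of $I$. By independence,
\[
|Z_A(\mathcal I\cup\{I\})-Z_A(\mathcal I)|\le M^{3^d\kappa}P(X_I\ne1)Z_A(\mathcal I').
\]
By the induction hypothesis, $Z_A(\mathcal I')\le2^{3^d}Z_A(\mathcal I)$. This proves \eqref{eq:ratio}. For $A=\emptyset$ we have $P(X_I\neq1)\le h^3$, so the same computation gives $Z_\emptyset\ge e^{-Ch^3|B|}$.

For $x\notin A$ we have $Z_{A\cup\{x\}}=(1+w_xq_x)Z_A$, with $q_x=E[\delta_x\prod_IX_I]/Z_A$. If $x$ is the only contact in its block and the neighboring ones, the corresponding factors $X_I$ equal $1$. The probability that $x$ is a contact but not the only one there is at most $C\ell^dh^{1+c}$. Using independence and \eqref{eq:ratio} as above, we get
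\[
q_x=P(\delta_x=1)+O(\ell^dh^{1+c}),
\]
uniformly in $A$ and $\go$.

{\sl Step 4: conclusion.} Adding the sites one at a time, $Z_\varphi\ge Z_\emptyset\prod_{x\in B}(1+w_xq_x)$, where $q_x$ depends only on the earlier weights. For $q=O(h)$,
\[
\bbE(1+w_0q)^{-\theta}=1-\theta hq+\tfrac12\theta(1+\theta)vq^2+O(\theta h^3).
\]
At $q=q_x$ this is at most $1-\theta(1-C\theta)f_*$ if $x$ is in the bulk. It is at most $1+C\theta h^2$ at the other sites, whose number is at most $C\theta|B|$. Multiplying these bounds ends the proof.
\end{proof}

\end{document}
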